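\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,times}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\p}{\partial}
\newcommand{\op}{\operatorname}
\newcommand{\ttimes}{\mathbin{\tilde\times}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title{Common stabilizations and the limits of the Giroux correspondence}
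\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the Giroux correspondence of Breen, Honda and Huang, and show that its Weinstein hypothesis cannot be traded for a topological one. Any two strongly Weinstein open books of a closed contact manifold have a common positive stabilization. On the other hand, in dimension at least $9$ and when $b_1>0$, every open book with a Weinstein page is smoothly isomorphic to an open book of the same contact manifold which is not stably equivalent to any open book with a Weinstein page. When $b_1\geq 2$ there are infinitely many stable classes of these. As corollaries we obtain (i) Liouville structures on $S^1\times D^{2n-1}$, $n\geq 4$, which cannot be deformed to Weinstein structures, answering a question of Breen and Christian, and (ii) Lefschetz fibrations which are smoothly standard but are not related to Weinstein ones by the usual moves.
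\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Giroux's correspondence \cite{Gi02} describes contact structures by open book decompositions, considered up to positive stabilization. In dimensions greater than three its uniqueness half was proved by Breen, Honda and Huang \cite{BHH}, for open books all of whose pages are Weinstein. Their theorem joins two such open books by a chain of stabilizations and destabilizations. It leaves aside open books whose pages are only Liouville.

In this paper we remove the destabilizations from the conclusion, and we show that no condition on the topology of the open book can take the place of the Weinstein hypothesis.

\subsection{Main results}

Let $(M,\xi)$ be a closed connected cooriented contact manifold of dimension $2n+1$. We follow the terminology of \cite{BHH}. A supporting open book decomposition (OBD) has Liouville pages, and is recorded by a reference page $W$ and a monodromy $\phi$. A Liouville domain is {\em $1$-Weinstein} if its Liouville field is gradient-like for a function with only Morse and birth-death critical points, and {\em $2$-Weinstein} if swallowtails are also allowed. The OBD is {\em weakly Weinstein} if $W$ is Weinstein, and {\em strongly Weinstein} if in addition every page is $1$-Weinstein.

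\begin{defn}
Let $D\subset W$ be a Lagrangian disk with Legendrian boundary, $h$ a Weinstein $n$-handle attached along $\p D$, and $\tau$ the Dehn twist about the union of $D$ and the core of $h$. Then $(W\cup h,\phi\tau)$ and $(W\cup h,\tau\phi)$ are the {\em (positive) stabilizations} of $(W,\phi)$ along $D$.
\end{defn}

\begin{defn}
Two OBDs are {\em Liouville equivalent} if they are related by conjugations and homotopies of supporting OBDs. They are {\em weakly} (resp.\ {\em strongly}) {\em equivalent} if the homotopies keep the reference page $1$-Weinstein (resp.\ all pages $2$-Weinstein). They are Liouville, weakly or strongly {\em stably equivalent} if stabilizations and destabilizations are allowed as well. In the last two cases the disks must be regular.
\end{defn}

Liouville stable equivalence is the coarsest of these relations. Our starting point is the following.

\begin{theorem}[Breen--Honda--Huang \cite{BHH}]\label{thm:BHH}
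All strongly Weinstein OBDs of $(M,\xi)$ lie in a single strong stable equivalence class.
\end{theorem}

Our first result strengthens its conclusion. The case $n=1$ is due to Licata and V\'ertesi \cite{LV}, and from now on $n\geq 2$.

\begin{theorem}[Common stabilization]\label{thm:common}
Any two strongly Weinstein OBDs of $(M,\xi)$ become strongly equivalent after finitely many positive stabilizations of each.
\end{theorem}

Next we turn to the hypothesis. Stabilization does not change the homology of the page above degree $n$, so Theorem~\ref{thm:BHH} cannot hold for all Liouville pages. This observation is attributed to van Koert in \cite{BHH}. The natural hope is that the correspondence holds once the page has the topology of a Weinstein domain. Our second and principal result is that this is false. Consider the following condition on a group:
\begin{itemize}
\item[$(\ast)$] Some homomorphism to a residually finite group has an element of infinite order in its image.
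\end{itemize}
It holds for $\pi_1(M)$ if $b_1(M)>0$, and also if $\pi_1(M)$ is an infinite linear group.

\begin{theorem}[Failure for Liouville pages]\label{thm:main}
Suppose that $\dim M=2n+1\geq 9$ and that $\pi_1(M)$ satisfies $(\ast)$. For every weakly Weinstein OBD $(W,\phi)$ of $(M,\xi)$ there is an OBD $(P,\phi)$ of $(M,\xi)$ such that:
\begin{enumerate}
\item $W$ is a Liouville subdomain of $P$, the complement $P\setminus\op{int}W$ is diffeomorphic to $\p W\times[0,1]$, and the monodromy is $\phi$ extended by the identity;
\item $(P,\phi)$ is not Liouville stably equivalent to any weakly Weinstein OBD.
\end{enumerate}
If $b_1(M)\geq 2$, then there are infinitely many such OBDs, no two of which are Liouville stably equivalent.
\end{theorem}

Strongly Weinstein OBDs always exist \cite{Gi02,BCHH}. By (1), the OBDs $(W,\phi)$ and $(P,\phi)$ are smoothly isomorphic, by an isomorphism which respects the homotopy class of the almost symplectic structure on the page. For instance, the standard contact $S^1\times S^{2n}$, $n\geq4$, has two OBDs with page $S^1\times D^{2n-1}$ and trivial monodromy which are not stably equivalent.

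\begin{remark}
We do not know whether Theorem~\ref{thm:main} holds in dimensions $5$ and $7$, or for simply connected $M$. We also do not answer the following question from \cite{BHH}, which lies between our two theorems.
\end{remark}

\begin{question}\label{q:weak}
Does every weak stable equivalence class contain a strongly Weinstein OBD?
\end{question}

By Theorem~\ref{thm:reorder} below, this is the same as asking whether every weakly Weinstein OBD becomes weakly equivalent to a strongly Weinstein one after stabilizations alone.

\subsection{Some corollaries}

A Liouville domain is of {\em Weinstein type} if it is deformation equivalent to a Weinstein domain. Breen and Christian \cite[Question 1.2]{BC} ask whether every Liouville domain with the homotopy type of a half-dimensional complex is of Weinstein type. The answer is no.

\begin{cor}\label{cor:liouville}
Let $W$ be a connected Weinstein domain of dimension $2n\geq 8$ whose fundamental group satisfies $(\ast)$, for example $S^1\times D^{2n-1}$. Then $W$ carries a Liouville structure, in the same almost symplectic class, which is not of Weinstein type and does not become so after attaching Weinstein $n$-handles.
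\end{cor}

To our knowledge, all earlier examples of Liouville domains not of Weinstein type were detected by their homotopy type.

An {\em abstract Lefschetz fibration} $(F;\cL)$ is a Liouville domain $F$ with a list $\cL$ of exact parametrized Lagrangian spheres. Its total space $|F;\cL|$ is $F\times D^2$ with handles attached along the lifts of these spheres. The {\em moves} are deformation, cyclic permutation, Hurwitz moves and stabilization \cite{GP}. Uniqueness up to these moves for Weinstein fibers is a corollary of Theorem~\ref{thm:BHH}; see \cite{BHH}.

\begin{cor}\label{cor:lefschetz}
Let $(W;\cL)$ be an abstract Lefschetz fibration with connected Weinstein fiber, whose total space has dimension at least $10$ and fundamental group satisfying $(\ast)$. Then there is a smoothly isomorphic $(P;\cL)$, with deformation equivalent total space, which is not related by the moves to any fibration with Weinstein fiber.
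\end{cor}

\subsection{Review of earlier work}

The proof of Theorem~\ref{thm:common} is short. It takes Theorem~\ref{thm:BHH} as input and reorders a chain of moves by the method of \cite{LV}. What we add is the bookkeeping for regular disks and for the Weinstein structures on the pages.

Theorem~\ref{thm:main} is built on the product of two known $4$-dimensional domains. One is the torus bundle domain of Mitsumatsu \cite{Mi} and Geiges \cite{Ge}, which becomes Weinstein after multiplication by a disk, by Breen and Christian \cite{BC}; see also \cite{EOY}. The other is Ramanujam's contractible surface, whose symplectic topology was studied by Seidel and Smith \cite{SS,Se}.

Cieliebak, Lazarev, Massoni and Moreno \cite{CLMM} studied Lagrangian cylinders in the first domain and showed that they fail Abouzaid's generation criterion. Dimitroglou Rizell \cite{DR} gave vanishing and nonvanishing criteria for wrapped Floer cohomology there. The idea that a failure of generation could exhibit non-Weinstein manifolds appears in work of Ganatra, Pardon and Shende \cite{GPS2}, whose theorems we use throughout. The stop in Section~\ref{sec:wrap} is a variant of Sylvan's Viterbo sector \cite{Sy}. The main new ingredient is Lemma~\ref{lem:vanish}, in which we wrap by a positive flow that is tangent to the stop.

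\step{Organization of the paper.} Section~\ref{sec:prelim} collects the results we quote and introduces the basic example. In Section~\ref{sec:proof} we reduce the main theorems to three statements, which are proved in Sections~\ref{sec:reorder}, \ref{sec:wrap} and \ref{sec:graft}. The corollaries are deduced in Section~\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Liouville domains and handles}

We write $\widehat W$ for the completion of a Liouville domain, $\fc_W$ for its core, and $\simeq$ for deformation equivalence. Corners of products are rounded. We use the following standard facts.

\begin{itemize}
\item[(L1)] Given a homotopy $\lambda^t$ of Liouville structures on a domain, after pulling back by an isotopy of the completion we may assume that $\lambda^t-\lambda^0$ is exact and supported in a fixed compact set \cite[Proposition 11.8]{CE}. In particular handle attachments can be carried along a deformation.
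\item[(L2)] A small isotopy makes the attaching sphere of a Weinstein handle disjoint from any finite set of Legendrians.
\item[(L3)] A subcritical Weinstein structure on a product cobordism of dimension at least $6$ is Weinstein homotopic, relative to the negative end, to one without critical points \cite[Theorem 14.1, Corollary 14.2]{CE}.
\end{itemize}

\subsection{Abstract open books}

An abstract OBD is a triple $(W,\lambda,\phi)$, where $\phi$ is an exact symplectomorphism equal to the identity near $\p W$. We freely enlarge $W$ inside $\widehat W$. A conjugation is a change of the identification of the page, and it carries the Liouville forms along.

In the strong setting we must also remember the other pages. If $\lambda$ is Weinstein, a {\em strong monodromy} is a monodromy $\phi$ together with a path of $1$-Weinstein primitives of $d\lambda$ from $\lambda$ to $\phi^*\lambda$, constant near $\p W$. A strongly Weinstein OBD is a Weinstein domain with a strong monodromy. Strong monodromies compose by concatenation of paths, and they extend trivially over handles attached to $\p W$.

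A disk $D$ is {\em regular} \cite{EGL} if there is a Weinstein homotopy through primitives of $d\lambda$, constant near $\p W$, to a form whose Liouville field is tangent to $D$. Such a homotopy, together with a model path near the sphere, makes the twist $\tau$ a strong monodromy of $W\cup h$. This is how a stabilization of a strongly Weinstein OBD is strongly Weinstein. In the weak and strong settings we regard the homotopy and the path as part of the stabilization. Our arguments do not depend on the choice of model path.

\subsection{Wrapped Floer theory}

Floer groups are ungraded, with coefficients in $\Z/2$. Lagrangians in Liouville manifolds are exact and cylindrical at infinity. For a Liouville manifold $Q$ and a closed set $\ff\subset\p_\infty Q$, called a stop, let $\cW(Q,\ff)$ be the partially wrapped Fukaya category \cite{GPS1,GPS2}. By (L1), $\cW(Q)=\cW(Q,\varnothing)$ is a deformation invariant.

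\begin{itemize}
\item[(F1)] {\em Continuation elements} \cite[Section 3]{GPS1}, \cite[Section 2]{GPS2}. An isotopy $L\leadsto L^w$ which is positive at infinity has a continuation element in $HF(L^w,L)$. This element is invariant under homotopy of positive isotopies and is multiplicative under concatenation. The object $L$ is zero in $\cW(Q,\ff)$ if and only if some positive isotopy avoiding $\ff$ has vanishing continuation element. If $\ff=\varnothing$, it suffices to consider the Reeb flow of any one contact form.

\item[(F2)] {\em K\"unneth} \cite[Theorem 1.5]{GPS2}. There is a fully faithful bilinear functor from a pair of partially wrapped categories to the category of the product. It sends $(L,K)$ to a canonical cylindrical perturbation $L\ttimes K$ of $L\times K$. No perturbation is needed if the Liouville forms vanish on $L$ and $K$. In particular $K\mapsto K\ttimes i\R$ is a fully faithful functor
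$$\cW(\widehat P)\to\cW(\widehat P\times\C,\ \fc_P\times\{\pm\infty\}),$$
and $K\ttimes i\R$ is zero in $\cW(\widehat P\times \C)$, since $\cW(\C)=0$.

\item[(F3)] {\em Stop removal} \cite[Theorem 1.20]{GPS2}. For $\ff\subset\fg$ there is a functor $\cW(Q,\fg)\to\cW(Q,\ff)$ which is the identity on objects. If $\fg\setminus\ff$ is mostly Legendrian, this functor is the quotient by the linking disks of the Legendrian part of $\fg\setminus\ff$. For the stop in (F2), the linking disk to the core of a critical handle of $P$ is the image of its cocore; see the proof of \cite[Theorem 1.13]{GPS2}.

\item[(F4)] {\em Subcritical handles} \cite[Corollary 1.29]{GPS2}. Let $\ff$ be the core of a Liouville hypersurface. Attaching a subcritical handle to $Q$ away from $\ff$ and $\p_\infty L$ does not change the endomorphisms of $L$ in $\cW(Q,\ff)$.
\end{itemize}

We also need an observation about a finite covering $\pi:Q'\to Q$. Holomorphic strips and triangles lift. Hence sending an intersection point to the sum of its preimages defines maps $HF(L_1,L_0)\to HF(\pi^{-1}L_1,\pi^{-1}L_0)$ which respect products and the units of small pushoffs. They therefore respect continuation elements, and we obtain:

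\begin{itemize}
\item[(F5)] If a positive isotopy of $L$ has vanishing continuation element, then so does the lifted isotopy of each component of $\pi^{-1}(L)$. In particular, if $L$ is zero in $\cW(Q,\ff)$, then each such component is zero in $\cW(Q',\pi^{-1}\ff)$.
\end{itemize}

\subsection{The domain \texorpdfstring{$J$}{J}}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T^2=\R^2/\Z^2$. Choose linear coordinates on $\R^2$ in which $A(x,y)=(\mu^{-1}x,\mu y)$, where $\mu>1$. Put
$$\overline V=\{(x,y,p,q)\in T^2\times\R^2 \mid q>0,\ |pq|\leq 1\},\qquad \lambda_V=p\,dx+q\,dy.$$
The map $(x,y,p,q)\mapsto(\mu^{-1}x,\mu y,\mu p,\mu^{-1}q)$ preserves $\lambda_V$ and generates a free proper $\Z$-action. The quotient $V$ is the torus bundle domain. Its Liouville field is $p\p_p+q\p_q$, its core $Y=\{p=0\}$ is the mapping torus of $A$, and $V\cong Y\times[-1,1]$. By \cite[Theorem 1.10]{BC}, $V\times D^2$ is of Weinstein type.

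Let $R$ be the Weinstein domain of Ramanujam's surface. It is contractible, has dimension $4$, and has nonzero symplectic cohomology \cite{SS}, \cite[Section 5]{Se}. The open-closed map from the Hochschild homology of the cocores to symplectic cohomology is an isomorphism \cite{CDGG}. So some cocore of $R$ is nonzero in $\cW(\widehat R)$.

For $n\geq 4$ define
$$X=R\times D^*T^{n-4},\qquad J=V\times X,\qquad S=Y\times T^{n-4}.$$
Then $\dim J=2n$, and $S$ is a closed parallelizable $(n-1)$-manifold. Let $\epsilon:\pi_1(J)\to\Z$ be the homomorphism of the cover $\overline J=\overline V\times X$, and let $J_d=V_d\times X$ be the corresponding $d$-fold cyclic cover.

\begin{lemma}\label{lem:J}\mbox{}
\begin{enumerate}
\item There is a map $f:S\to\p J$ such that $S\to J$ is a simple homotopy equivalence and $f^*\xi_{\p J}$ is a trivial complex bundle.
\item $J\times D^2$ is deformation equivalent to a subcritical Weinstein domain.
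\item There is a Lagrangian $L_J\cong S^1\times\R^{n-1}$ in $\widehat J$ on which the Liouville form vanishes, such that $\epsilon$ maps $\pi_1(L_J)$ isomorphically to $\Z$ and the preimage of $L_J$ is nonzero in $\cW(\widehat J_d)$ for every $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $J\cong S\times\Delta$, where $\Delta=[-1,1]\times R\times D^{n-4}$ is compact and contractible. Let $f$ be the inclusion of $S\times\{\mathrm{pt}\}$, for a point of $\p\Delta$. The fields $q\p_x$ and $q^{-1}\p_y$ descend to $V$ and frame a Lagrangian subbundle, so $TV$ and $TJ$ are trivial complex bundles. Thus $f^*\xi_{\p J}$ is stably trivial. It has complex rank $n-1$ over an $(n-1)$-manifold, so it is trivial.

(2) The $6$-dimensional Weinstein domain $R\times D^2$ is contractible and has handles of index at most $2$, so its boundary is simply connected. Removing a $0$-handle leaves a subcritical h-cobordism, which is a product. By (L3), $R\times D^2\simeq D^6$. Hence
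$$J\times D^2\simeq (V\times D^2)\times D^*T^{n-4}\times D^4,$$
which is the product of $D^4$ with a domain of Weinstein type.

(3) The cylinder $\ell=\{x=y=0\}\subset\widehat V$ is one of those in \cite{CLMM}, and $\lambda_V|_\ell=0$. Let $\ell_d$ be its preimage in $\widehat V_d$. The Reeb field on $\{pq=\pm1\}$ is $\pm\frac12(q\p_x+p\p_y)$. So each Reeb chord of $\p\ell_d$ is a loop in a torus fiber, representing a nonzero element of $\Z^2\subset\pi_1(V_d)=\Z^2\rtimes\Z$. Since $\pi_1(\ell_d)$ is the factor $\Z$, no chord is homotopic into $\ell_d$ relative to its endpoints. The wrapped complex splits according to these homotopy classes, and its trivial summand computes $H^*(\ell_d)\neq0$. Let $L_J$ be the product of $\ell$, a nonzero cocore of $R$, and a cotangent fiber of $T^{n-4}$. The fiber is nonzero by the same argument, and (F2) finishes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

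In this section we prove Theorems~\ref{thm:common} and \ref{thm:main}, assuming Theorems~\ref{thm:reorder}, \ref{thm:obstruction} and \ref{thm:graft}.

\step{Idea of proof.} Since destabilizations can be postponed, a page which is stably equivalent to a Weinstein page becomes Weinstein after attaching $n$-handles. Its wrapped category is then generated by disks, and the same holds in every finite cover. We show that in a large enough cover these disks cannot generate $L_J$. Finally, $J$ can be inserted into a page without changing either the smooth open book or the contact manifold, because $J\times D^2$ is subcritical.

\subsection{Three main steps}\mbox{}

\step{Step 1: Reordering stabilizations.} The following holds in each of the Liouville, weak and strong settings.

\begin{theorem}\label{thm:reorder}
Suppose that $\cO$ and $\cO'$ are joined by a chain of equivalences, $u$ stabilizations and $v$ destabilizations. Then an OBD obtained from $\cO$ by $u$ stabilizations is equivalent to one obtained from $\cO'$ by $v$ stabilizations.
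\end{theorem}

\step{Step 2: An obstruction which survives handle attachment.} Let $n\geq4$.

\begin{defn}
A {\em presented domain} is a connected Liouville domain $P$ obtained from a disjoint union $\bJ=J^1\sqcup\dots\sqcup J^r$ of $r\geq 0$ copies of $J$ by attaching Weinstein handles, possibly including $0$-handles, such that each map $\pi_1(J^i)\to\pi_1(P)$ factors through $\epsilon$. The image $g_i\in\pi_1(P)$ of $1\in\Z$, defined up to conjugacy, is the {\em $i$th axis}. A homomorphism $\rho:\pi_1(P)\to\Gamma$ {\em unrolls} $P$ if $\Gamma$ is residually finite and every $\rho(g_i)$ has infinite order.
\end{defn}

Attaching $n$-handles to a presented domain changes neither its fundamental group nor its axes. A Weinstein domain is a presented domain with $r=0$, and it is unrolled by the trivial homomorphism.

\begin{theorem}\label{thm:obstruction}
Let $P\simeq P^*$ be presented domains, and identify their fundamental groups by the deformation. Suppose that some homomorphism unrolls $P$. Then no homomorphism which unrolls $P^*$ kills an axis of $P$. In particular, if $P$ has an axis, then it is not of Weinstein type.
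\end{theorem}

\step{Step 3: Grafting $J$ onto a page.}

\begin{theorem}\label{thm:graft}
Let $W$ be a connected Weinstein domain of dimension $2n\geq8$, and let $g_1,\dots,g_r\in\pi_1(W)$. There is a presented domain $P$ with axes $g_1,\dots,g_r$, containing $W$ as a Liouville subdomain, such that:
\begin{enumerate}
\item $P\setminus\op{int}W$ is diffeomorphic to $\p W\times[0,1]$;
\item for every monodromy $\phi$ of $W$, the OBDs $(W,\phi)$ and $(P,\phi)$ give contactomorphic manifolds;
\item $|P;\cL|\simeq|W;\cL|$ for every abstract Lefschetz fibration $(W;\cL)$.
\end{enumerate}
\end{theorem}

\subsection{Proofs of Theorems~\ref{thm:common} and \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:common}]
Apply Theorem~\ref{thm:reorder}, in the strong setting, to a chain given by Theorem~\ref{thm:BHH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifold $M$ is the union of two copies of $W\times[0,1]$, so it is obtained from one of them by attaching handles of index at least $n+1$. Hence $\pi_1(W)\cong\pi_1(M)$. By $(\ast)$ there are a homomorphism $\rho$ to a residually finite group and an element $g$ such that $\rho(g)$ has infinite order. Let $P$ be given by Theorem~\ref{thm:graft}, with the single axis $g$. Then $(P,\phi)$ is an OBD of $(M,\xi)$ satisfying (1).

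Suppose that $(P,\phi)$ is Liouville stably equivalent to an OBD with Weinstein page $W'$. By Theorem~\ref{thm:reorder}, attaching $n$-handles to $P$ and to $W'$ gives deformation equivalent domains. The first is unrolled by $\rho$ and the second is Weinstein. This contradicts Theorem~\ref{thm:obstruction} and proves (2).

Now let $b_1(M)\geq2$. Choose $g_1,g_2,\dots$ whose classes span distinct lines in $H_1(M;\Q)$, and let $P_r$ be given by Theorem~\ref{thm:graft} with axes $g_1,\dots,g_r$. The map to $H_1/\text{torsion}$ unrolls $P_r$, so (1) and (2) hold for all $r\geq1$. Suppose that $(P_r,\phi)$ and $(P_s,\phi)$ are Liouville stably equivalent, with $r>s$. Attaching $n$-handles gives presented domains $P\simeq P^*$ with $r$ and $s$ axes. In $H_1(P;\Q)\cong H_1(P^*;\Q)$, some axis $g_i$ of $P$ spans a line which contains no axis of $P^*$. The image of $\pi_1(P)$ in $H_1(P;\Q)/\Q g_i$ is finitely generated and free abelian. The resulting homomorphism unrolls $P^*$ and kills $g_i$, again contradicting Theorem~\ref{thm:obstruction}.
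\end{proof}

\section{Reordering stabilizations}\label{sec:reorder}

In this section we prove Theorem~\ref{thm:reorder}. Fix one of the three settings and write $\cong$ for equivalence in that setting.

\begin{lemma}\label{lem:transport}\mbox{}
\begin{enumerate}
\item $(W\cup h,\phi\tau)\cong(W\cup h,\tau\phi)$.
\item If $\cO\cong\cO'$, then every stabilization of $\cO$ is equivalent to a stabilization of $\cO'$.
\item Up to equivalence of the stabilization, the boundary of the disk may be moved by any Legendrian isotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Move the reference page along the path from $\lambda$ to $\tau^*\lambda$, using the linear path in the Liouville setting. This is a homotopy of the required kind. Then $\tau$ conjugates $(W\cup h,\tau^*\lambda,\phi\tau)$ to $(W\cup h,\lambda,\tau\phi)$.

(2) This is clear for a conjugation. Let $(W,\lambda^t,\phi^t)$ be a homotopy. In the strong setting we may take the reference pages to be $1$-Weinstein, since swallowtails are isolated. By (L1), and after enlarging $W$, we may assume that $\lambda^t-\lambda^0$ is exact and that all the data are constant near $\p W$. Then the disk $D$, the handle $h$ and the twist $\tau$ can be taken independent of $t$.

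In the weak and strong settings, we make $D$ regular for $\lambda^t$ by first running $\lambda^s$ back from $s=t$ to $s=0$. As the path from $\lambda^t$ to $\tau^*\lambda^t$ we take this backward path, then the given path from $\lambda^0$ to $\tau^*\lambda^0$, then $\tau^*\lambda^s$ for $0\le s\le t$. These choices are continuous in $t$. So $(W\cup h,\lambda^t,\phi^t\tau)$ is a homotopy of the required kind.

(3) Extend the Legendrian isotopy to a contact isotopy of $\p W$. Extend that to an exact symplectic isotopy $\psi_t$ of $\widehat W$ which is supported in the cylindrical end and preserves $\lambda$ near infinity. The homotopy $\psi_t^*\lambda$, followed by conjugation by $\psi_1$, is a self-equivalence of the OBD which carries $D$ to $\psi_1(D)$. Now use the proof of (2).
\end{proof}

\begin{lemma}\label{lem:diamond}
If $\cO_1$ and $\cO_2$ are stabilizations of equivalent OBDs, then a stabilization of $\cO_1$ is equivalent to a stabilization of $\cO_2$.
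\end{lemma}

\begin{proof}
By Lemma~\ref{lem:transport} and (L2) we may assume that
$$\cO_1=(W\cup h_1,\tau_1\phi),\qquad \cO_2=(W\cup h_2,\phi\tau_2),$$
where the disks $D_1,D_2\subset W$ have disjoint boundaries and the handles are disjoint. The interiors of the disks may meet. Then $D_2$ is a Lagrangian disk with Legendrian boundary in $W\cup h_1$. In the weak and strong settings, its regularizing homotopy and the path for $\tau_2$ are constant near the boundary, so they extend over $h_1$. The same holds with the indices exchanged. Therefore
$$(W\cup h_1\cup h_2,\ \tau_1\phi\tau_2)$$
is a stabilization of $\cO_1$ along $D_2$ and a stabilization of $\cO_2$ along $D_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reorder}]
Regard the chain as a word in the two operations, acting on equivalence classes. By Lemma~\ref{lem:diamond}, a destabilization followed by a stabilization can be replaced by a stabilization followed by a destabilization. This preserves $u$ and $v$ and lowers the number of pairs in the wrong order. So we reach a word in which all stabilizations come first. By Lemma~\ref{lem:transport}(2), the intermediate equivalences can then be moved to the middle of the chain.
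\end{proof}

\section{Wrapping along the stop}\label{sec:wrap}

In this section we prove Theorem~\ref{thm:obstruction}. Let $P$ be a presented domain. By (L2), after a deformation fixing $\bJ$, we may assume that its $n$-handles are attached last, along disjoint spheres, and that all handles are attached away from the copies of $L_J$. The copy of $L_J$ in $J^i$ then extends by the Liouville flow to a Lagrangian $L_i\subset\widehat P$ on which the Liouville form vanishes. Its fundamental group is generated by $g_i$.

Let $P'\to P$ be a finite cover. The preimage $\bJ'$ of $\bJ$ is a disjoint union of domains $J_d$, and $P'$ is obtained from $\bJ'$ by attaching the lifted handles. Put
$$Q'=\widehat P'\times\C,\qquad \fg'=\fc_{P'}\times\{\pm\infty\},\qquad \ff'=\fc_{\bJ'}\times\{\pm\infty\}\subset\fg',$$
omitting the primes for the trivial cover. By (F2) and (F3) there is a functor
$$\Phi:\cW(\widehat P')\to\cW(Q',\fg')\to\cW(Q',\ff'),\qquad K\mapsto K\ttimes i\R.$$
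The perturbation $\ttimes$ is compatible with finite covers, since the choices defining it can be pulled back.

\subsection{Two properties of \texorpdfstring{$\Phi$}{Phi}}

\begin{lemma}\label{lem:nonzero}
For every finite cover $P'$ and every component $L'$ of the preimage of $L_i$, we have $\Phi(L')\neq0$.
\end{lemma}

\begin{proof}
The manifold $Q'$ is obtained from $\widehat{\bJ}'\times\C$ by attaching a handle $h\times D^2$ for each handle $h$ of $P'$. These handles have index at most $n$ in dimension $2n+2$, so they are subcritical. They are attached away from $\ff'$ and from $L'\times i\R$. By (F4) we may compute the endomorphisms of $L'\times i\R$ in $\cW(\widehat{\bJ}'\times\C,\ff')$. By (F2) they are the endomorphisms of the preimage of $L_J$ in some $\cW(\widehat J_d)$. These are nonzero by Lemma~\ref{lem:J}(3).
\end{proof}

\begin{lemma}\label{lem:generate}
If $\Phi(L)=0$ for an object $L$ of $\cW(\widehat P')$, then $L$ is split-generated by the cocores of the $n$-handles of $P'$.
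\end{lemma}

\begin{proof}
The set $\fc_{P'}\setminus\fc_{\bJ'}$ is the union of the stable manifolds of the handles. So $\fg'\setminus\ff'$ is mostly Legendrian, and its Legendrian part comes from the $n$-handles. By (F3), $L\ttimes i\R$ is split-generated in $\cW(Q',\fg')$ by linking disks, and these are the images of the cocores. The functor in (F2) is fully faithful, so the lemma follows.
\end{proof}

For $\bJ=\varnothing$ this is the proof of generation by cocores given in \cite{GPS2}.

\subsection{A vanishing lemma}

The function $q$ on $\overline V$ is positive and homogeneous, and its Hamiltonian field $\p_y$ is tangent to the core. It lets us wrap as far as we like without meeting the stop. It does not descend to $V$, but a bounded part of it descends to a large finite cover.

\begin{lemma}\label{lem:vanish}
Let $\rho$ unroll $P$, and let $K\subset\widehat P$ be a connected Lagrangian with $\rho(\pi_1K)=1$. There is a finite cover of $P$ such that, in it and in every further finite cover, $\Phi$ kills each component of the preimage of $K$.
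\end{lemma}

\begin{proof}
We may assume that $\rho$ is onto $\Gamma$. By (F5) it suffices to find one finite cover with the stated property. Write $N=K\ttimes i\R\subset Q$ and $\Sigma=\p_\infty Q$.

\step{Step 1: The wrapping time.} Give $\C$ the Liouville form $\frac12r^2d\theta$. The hypersurface $\bJ\times\{r^2=2\}$ is transverse to the Liouville field and embeds $\bJ\times S^1$ in $\Sigma$, with
$$\ff=\fc_\bJ\times\{0,\pi\}.$$
Choose a contact form $\alpha$ on $\Sigma$ which equals $\lambda+d\theta$ near $\bJ\times S^1$. Its Reeb field is $\p_\theta$ there, so the Reeb flow preserves $\bJ\times S^1$ and its complement. By (F2), $N$ is zero in $\cW(Q)$. By (F1), there is $T>0$ such that the Reeb flow for time $T$ has vanishing continuation element on $N$. This isotopy may cross $\ff$.

\step{Step 2: A larger Hamiltonian.} Let $\widetilde Q$ and $\widetilde\Sigma$ be the $\Gamma$-covers. Since $\rho$ unrolls $P$, the preimage of $\bJ\times S^1$ is a locally finite disjoint union of copies of $\overline J\times S^1$. Since $\rho(\pi_1K)=1$, the Lagrangian $N$ has a lift $\widetilde N\subset\widetilde Q$, whose boundary at infinity $\widetilde\Lambda$ is compact. So $\widetilde\Lambda$ meets only finitely many copies of $\overline J\times S^1$. There are $0<q_-<q_+$ such that it meets each of them inside the compact {\em band} $\{q_-\leq q\leq q_+\}$.

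Choose cutoff functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\chi$ on $(0,\infty)$ has compact support and equals $1$ near $[q_-,q_+]$;
\item $\beta$ on $J$ is the product of a function of $pq$ and a function on $X$, equals $1$ near $\fc_J$, and vanishes near $\p J$.
\end{itemize}
Put $c=T+1$, and choose $b$ such that $bq\geq c$ on the support of $\chi$. Define
$$\widetilde H=c+\beta\,\chi(q)\,(bq-c)$$
on the finitely many copies of $\overline J\times S^1$ which meet $\widetilde\Lambda$, and $\widetilde H=c$ elsewhere on $\widetilde\Sigma$. Then $\widetilde H>T$ everywhere.

Let $Z$ be the part of these copies on which $q\in\op{supp}\chi$. It is compact, so only finitely many nontrivial elements of $\Gamma$ fail to move $Z$ off itself. By residual finiteness there is a normal subgroup $\Gamma'$ of finite index containing none of them. Then $Z$ embeds in $\Sigma'=\widetilde\Sigma/\Gamma'$, which is the boundary at infinity for a finite cover $P'$. Define $H$ on $\Sigma'$ to be $\widetilde H$ on the image of $Z$ and $c$ elsewhere. Let $N'\subset Q'$ be the image of $\widetilde N$.

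\step{Step 3: The flow of $H$ keeps $N'$ off the stop.} Outside $\bJ'\times S^1$ and near its boundary, the contact flow of $H$ is a multiple of the Reeb flow. So the complement of $\bJ'\times S^1$ is invariant, and it contains no point of $\ff'$.

On $\bJ'\times S^1$ the function $H$ does not depend on $\theta$. Its contact vector field is therefore
$$X_H+\bigl(H-\lambda(X_H)\bigr)\p_\theta,\qquad\text{where }\iota_{X_H}d\lambda=-dH.$$
Since $H$ does not depend on $x$ or $y$, the flow preserves $p$ and $q$. Hence the image of each band is invariant.

Near the part of $\ff'$ in a band we have $H=bq$. There $X_H=b\p_y$ and $\lambda(X_H)=bq=H$, so the contact vector field is $b\p_y$. Its flow preserves $\{p=0\}\times\fc_X\times\{0,\pi\}$. Thus the intersection of $\ff'$ with each band is invariant, and so is the rest of the band.

Every point of $\p_\infty N'$ lies either outside $\bJ'\times S^1$ or in a band, and none lies on $\ff'$. So its orbit never meets $\ff'$.

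\step{Step 4: Comparison.} Let $\psi_s^t$ be the flow of $H_s=(1-s)T+sH$, extended to a family of Hamiltonian flows on $Q'$. The path $s\mapsto\psi^1_s$ is positive at infinity. Indeed, its generating vector field is $\int_0^1(\psi_s^{1-t})_*\zeta\,dt$, where $\zeta$ is the contact vector field of the positive function $H-T$.

For $\sigma\in[0,1]$ consider the isotopy $\psi^t_\sigma(N')$, $0\le t\le 1$, followed by $\psi^1_s(N')$, $\sigma\leq s\leq1$. This is a homotopy of positive isotopies with fixed endpoints. For $\sigma=0$ the first part is the lifted Reeb flow for time $T$, whose continuation element vanishes by Step 1 and (F5). By (F1), the continuation element vanishes for $\sigma=0$, and hence also for $\sigma=1$. For $\sigma=1$ the isotopy is the flow of $H$, which avoids $\ff'$ by Step 3. Avoiding $\ff'$ is an open condition, so we are free to perturb the endpoints to be transverse to $N'$. Therefore $N'$ is zero in $\cW(Q',\ff')$.

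The deck group of $P'\to P$ preserves $\ff'$ and permutes the components of the preimage of $N$ transitively. So they are all zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:obstruction}}

Let $\rho$ unroll $P$, and suppose that $\rho^*$ unrolls $P^*$ and kills the axis $g_i$ of $P$. By (L1) we identify $\widehat P$ with $\widehat P^*$, along with all their finite covers and the wrapped categories of these. The two presentations give two functors $\Phi$ and $\Phi^*$. Let $K_1,\dots,K_m$ be the cocores of the $n$-handles of $P^*$.

Each $K_j$ is simply connected, so Lemma~\ref{lem:vanish} applies to $P$, $\rho$ and $K_j$. Since $\rho^*(g_i)=1$, it also applies to $P^*$, $\rho^*$ and $L_i$. Pass to a common finite cover $P'$ of the $m+1$ covers obtained in this way, and let $L'$ be a component of the preimage of $L_i$.

We have $\Phi^*(L')=0$. By Lemma~\ref{lem:generate} for $P^*$, the object $L'$ is split-generated by the lifts of the $K_j$. But $\Phi$ kills all these lifts, so $\Phi(L')=0$. This contradicts Lemma~\ref{lem:nonzero}.

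For the last assertion, take $P^*$ to be Weinstein and $\rho^*$ to be trivial. \qed

\section{Grafting}\label{sec:graft}

In this section we prove Theorem~\ref{thm:graft}.

\subsection{Construction of \texorpdfstring{$P$}{P}}

Since $W$ has handles of index at most $n$, we have $\pi_1(\p W)\cong\pi_1(W)$. Let $e_i:S\to\p W$ be the projection $S\to Y\to S^1$ followed by a loop representing $g_i$. Let $f_i:S\to\p J^i$ be the map of Lemma~\ref{lem:J}(1). The contact structure pulls back trivially under $e_i$, because $e_i$ factors through a circle, and under $f_i$ by that lemma. The bundle $TS\otimes\C$ is also trivial. By Gromov's $h$-principle for Legendrian immersions \cite[Chapter 7]{CE} and general position, we may homotope all these maps to disjoint Legendrian embeddings.

For each $i$, attach $D^*(S\times[0,1])$ to $W\sqcup\bJ$ along the Legendrians $e_i(S)$ and $f_i(S)$. This is a Liouville connected sum along $D^*S$ in the sense of Avdek \cite{Av}. It amounts to attaching one Weinstein $(k+1)$-handle for each $k$-handle of $S$. Call the result $P$.

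Up to simple homotopy, $P$ is the union of $W$, the cylinders $S\times[0,1]$, and $\bJ$. Each $S\to J^i$ is a simple homotopy equivalence, and therefore so is the inclusion $W\to P$. Under this equivalence $\pi_1(J^i)\to\pi_1(P)$ is the map induced by $e_i$. So $P$ is a presented domain with axes $g_1,\dots,g_r$.

\subsection{The smooth type}

Let $U=P\setminus\op{int}W$. Since $\pi_1(\p W)\cong\pi_1(W)$, van Kampen's theorem gives $\pi_1(U)\cong\pi_1(P)$. By excision, $\p W\to U$ is a simple homotopy equivalence.

The domain $J$ has a smooth handle decomposition with indices at most $3+2+(n-4)=n+1$, and hence so does $P$. The dual handles have index at least $n-1\geq3$, so $\pi_1(\p P)\cong\pi_1(P)$. By duality $U$ is an h-cobordism, and by the s-cobordism theorem it is a product. This proves (1).

\subsection{The contact manifold}

Let $M_W$ and $M_P$ be the contact manifolds of $(W,\phi)$ and $(P,\phi)$. The OBD $(\bJ,\op{id})$ describes $\p(\bJ\times D^2)$. Attaching a handle $h$ to the page and extending the monodromy by the identity corresponds to attaching the subcritical handle $h\times D^2$ along the same sphere in the binding \cite[Section 4]{vK}. So there is a Liouville cobordism
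$$E=\bigl((M_W\times[0,1])\sqcup(\bJ\times D^2)\bigr)\cup\bigcup_h\,(h\times D^2)$$
from $M_W$ to $M_P$, where $h$ runs over the handles of the connected sums. By Lemma~\ref{lem:J}(2) and (L1), we can deform $E$, relative to $M_W$, to a subcritical Weinstein cobordism.

Up to simple homotopy, $E$ is the union of $M_W$, the cylinders $S\times[0,1]$, and $\bJ\times D^2$. As before, $M_W\to E$ is a simple homotopy equivalence. The dual handles of $E$ have index at least $n+2$, so $\pi_1(M_P)\cong\pi_1(E)$. By the s-cobordism theorem $E$ is a product, and by (L3) it deforms to a Weinstein cobordism without critical points. Gray's theorem now shows that $M_P$ is contactomorphic to $M_W$. This proves (2).

Finally, let $\phi$ be the product of the Dehn twists about $\cL$. The handles $h\times D^2$ are attached along the binding, away from the lifts of $\cL$. So $|P;\cL|=|W;\cL|\cup E$, and (3) follows from the same deformation of $E$. \qed

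\section{Liouville domains and Lefschetz fibrations}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
Choose $\rho$ and $g$ by $(\ast)$, and let $P$ be given by Theorem~\ref{thm:graft} with the single axis $g$. By Theorem~\ref{thm:graft}(1), the symplectic inclusion $W\to P$ is isotopic through embeddings to a diffeomorphism. So the Liouville structure of $P$ pulls back to one on $W$ in the original almost symplectic class. The homomorphism $\rho$ unrolls $P$, and it also unrolls every domain obtained from $P$ by attaching $n$-handles. By Theorem~\ref{thm:obstruction}, none of these domains is of Weinstein type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lefschetz}]
Let $\dim W=2n\geq8$. The total space is obtained from $W\times D^2$ by attaching $(n+1)$-handles, so $\pi_1(W)$ satisfies $(\ast)$. Take $P$ as in the previous proof. By Theorem~\ref{thm:graft}(1) and (3), $(P;\cL)$ is smoothly isomorphic to $(W;\cL)$ and has a deformation equivalent total space.

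The boundary of a Lefschetz fibration carries an OBD whose page is the fiber. Each move changes this OBD by a Liouville equivalence or a stabilization. If $(P;\cL)$ were related by the moves to a fibration with Weinstein fiber, then by Theorem~\ref{thm:reorder} the domain $P$ would become of Weinstein type after attaching $n$-handles. We have just seen that it does not.
\end{proof}

\end{document}
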